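# Quantum representations of mapping class groups are irreducible and dense at every odd level

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the SO(3) Witten–Reshetikhin–Turaev representations of mapping class groups in genus at least two are irreducible and have dense image, for every odd level $p\ge5$ and all boundary colors. For closed surfaces, density was known only at prime levels, and even irreducibility was open at general composite levels. As a consequence, the level $\ell$ SU(2) representation of a closed surface of genus at least two is irreducible exactly when $\ell$ is odd or $\ell=2$.

## 1. Introduction

Let $p\ge5$ be odd, let $A$ be a primitive $2p$-th root of unity, and put $\Lambda=\{0,2,\dots,p-3\}$. Let $\Sigma$ be a compact connected oriented surface of genus $g$ whose $n$ boundary components ("holes") carry colors $\mathbf c\in\Lambda^n$. The SO(3) TQFT [BHMV] gives a projective representation of $\mathrm{Mod}(\Sigma)$ on a space $V_p(\Sigma,\mathbf c)$. The choices of $A$ give Galois conjugate representations. For suitable $A$, called unitary, they are unitary.

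### Previous results

*Irreducibility.* Roberts [Ro] proved irreducibility for closed surfaces and prime $p$. For colored boundary at prime level, see [Go1, Appendix A]. Koberda and Santharoubane [KS] treated SU(2) at any level when some hole has color 1. For closed surfaces at composite odd level, the best results I know are Korinman's [Ko]. They cover:

- $p=9$ with $g\ge2$;
- $p=15$ and $p=33$ with $g\ge3$;
- $g=2$, with $p$ the square of a prime or, under a further condition, a product of two primes.

*Density.* Freedman, Larsen and Wang [FLW] proved density for $p=5$, and for the Jones representations of braid groups. Larsen and Wang [LW] treated closed surfaces with $g\ge2$ and $p$ prime. The strongest result is due to Detcherry, Godfard and Santharoubane [DGS]. For **prime** $p$, they prove density for all colorings when $g\ge3$, in all but finitely many cases when $g=2$, and in many cases when $g=1$.

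The obstacle at composite level is that the eigenvalues of a Dehn twist need not distinguish the colors.

### New results

Let $\mu\in\Lambda$ be the even member of $\{\frac{p-3}2,\frac{p-1}2\}$. Define the *weight* of $(\Sigma,\mathbf c)$ to be $2g+\#\{l:c_l=\mu\}$.

**Theorem A.** Let $p\ge5$ be odd and $V_p(\Sigma,\mathbf c)\ne0$. If $g=1$, assume that at least two colors are nonzero. Then $V_p(\Sigma,\mathbf c)$ is irreducible.

**Theorem B.** Let $p\ge5$ be odd. If $g\ge2$, or more generally if the weight is at least 4, then the image of $\mathrm{Mod}(\Sigma)$ is Zariski dense in $\mathrm{PGL}(V_p(\Sigma,\mathbf c))$. For unitary $A$ it is dense in $\mathrm{PU}(V_p(\Sigma,\mathbf c))$.

**Theorem C.** Let $g\ge2$, and choose a unitary root for each odd $p\ge5$. Then $\mathrm{Mod}(\Sigma)$ has dense image in $\prod_{p,\mathbf c}\mathrm{PU}(V_p(\Sigma,\mathbf c))$.

**Corollary D.** For a closed surface of genus $g\ge2$, the level $\ell\ge1$ SU(2) representation ($V_{2\ell+4}$ in [BHMV]) is irreducible if and only if $\ell$ is odd or $\ell=2$.

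The "only if" direction of Corollary D is known [AF]. Some restriction in genus one is necessary, since the closed torus is reducible at $p=15$ [Ko]. I make no claim about one-holed tori.

### Method

The scheme is the one Drupieski and Kujawa [DK] use, following Marin [Ma], for Lie superalgebras generated by reflections:

1. Restrict $V$ along a branching rule, and find by induction a simple ideal $\mathfrak{sl}(W)$ whose natural module occurs once.
2. Use dimension constraints and irreducibility to force all of $\mathfrak{sl}(V)$.
3. Separate different modules by showing that they are neither isomorphic nor dual.

Here the branching rule is the gluing axiom. Related inductions appear in [FLW, LW].

The main difficulty is to supply irreducibility and a base case uniformly in $p$. Both come from one observation. Since 2 is a unit modulo $p$, repeated squaring of the root of unity is a Galois operation. It carries every four-holed sphere representation of dimension at least four to a variation of Hodge structure with top Hodge number one.

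Hodge structures on Galois conjugates of quantum representations are studied in [DM, BFM, Go2]. The integrals below go back to [DF, SV]; see also [FR].

## 2. Background

Put $q=A^2$ and $m=(p-1)/2$. Both $q$ and $-A$ have order $p$. Irreducibility and Zariski density are Galois invariant, so we may change $A$ freely. A subgroup of $\mathrm{PU}(V)$ is dense exactly when it is Zariski dense in $\mathrm{PGL}(V)$.

### 2.1 TQFT facts [BHMV]

**(T1) Gluing.** Cutting along a multicurve decomposes $V$ into *blocks*, indexed by the colorings of the curves. Each block is the tensor product of the spaces of the pieces, compatibly with their mapping class groups. For unitary $A$ the decomposition is orthogonal. Holes colored 0 may be capped off.

The space of a pair of pants colored $(a,b,c)$ is a line if $|a-b|\le c\le\min(a+b,2p-4-a-b)$, and is zero otherwise. In the first case we write $c\in a\otimes b$.

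**(T2) Eigenvalues.** On the block where a curve $\delta$ has color $x$, the Dehn twist $T_\delta$ acts by $(-A)^{x(x+2)}$. The curve operator $C_\delta$ acts by $-q^{x+1}-q^{-x-1}$.

**(T3) Multicurve operators span $\mathrm{End}\,V$.** Indeed, the skein module of a connected 3-manifold surjects onto the space of its boundary. The skein module of $\Sigma\times[0,1]$ is spanned by multicurves, and the space of its boundary is $\bigoplus_{\mathbf c}\mathrm{End}\,V_p(\Sigma,\mathbf c)$. This is also Roberts's starting point.

Put $\nu(c)=\min(c+1,p-1-c)$. This is a bijection $\Lambda\to\{1,\dots,m\}$ with $\nu(\mu)=m$. By (T1),
$$\#(x\otimes y)=\min(\nu(x),\nu(y)).\tag{1}$$
So $x\otimes y$ contains every color if and only if $x=y=\mu$. In particular $\mu\in\mu\otimes c$ for every $c$.

**(T4) If the weight is at least 2, then $V\ne0$.** Cut the handles along curves colored $\mu$. This gives a sphere with at least two holes colored $\mu$. Now apply $\mu\in\mu\otimes c$ repeatedly.

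### 2.2 Hodge theory and Lie algebras

All variations of Hodge structure (VHS) below are complex and polarizable, over smooth algebraic curves.

**(H1)** A VHS is a direct sum of sub-VHS whose local systems are irreducible. On an irreducible local system, the Hodge filtration is unique up to shift. The Hodge components of a global flat section are flat. See [De, §1] and [Sc].

**(H2)** A VHS extends across a puncture with trivial local monodromy [Sc].

**(H3)** On a compact curve, let $\theta$ be the Higgs field on the graded Hodge bundle. Every $\theta$-stable subsheaf has degree at most 0 [Si].

**(K)** Suppose a semisimple subalgebra of $\mathfrak{sl}_N$, $N\ge2$, contains a nilpotent element with one Jordan block. Then it acts irreducibly, and it either equals $\mathfrak{sl}_N$ or preserves a nondegenerate bilinear form [Ka, Theorem 11.6].

## 3. Four-holed spheres

**Proposition 1.** Every nonzero four-holed sphere representation at odd level is irreducible.

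**Proposition 2.** The four-holed sphere representation with colors $(\mu,\mu,\mu,\mu)$ has Zariski dense image in $\mathrm{PGL}_m$.

Write $k+1$ for the dimension. Proposition 1 is easy when $k\le2$. The colors occurring on any curve are then at most three consecutive even integers. For two of them, $x<x'$, the ratio of twist eigenvalues is $(-A)^{(x'-x)(x+x'+2)}$. This is not 1, because $x'-x\in\{2,4\}$ and $x+x'+2$ is an even integer in $(0,2p)$. So each $C_\delta$ is a polynomial in $T_\delta$, and (T3) gives irreducibility.

### 3.1 Reduction to a differential equation

We temporarily allow all Temperley–Lieb colors $0,\dots,p-2$. The color $J=p-2$ satisfies $J\otimes c=p-2-c$, and its double braiding with any color is scalar. Therefore tensoring two of the four colors with $J$ does not change the projective pure braid representation. Using such moves to minimize $\sum c_l$, we may assume
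$$c_l+c_{l'}\le p-2\qquad(l\ne l').\tag{2}$$
Then every classically allowed intermediate color is allowed at level $p$.

Define positive integers
$$a_0=1+\tfrac12|c_1+c_4-c_2-c_3|,\qquad a_z=1+\tfrac12|c_1+c_3-c_2-c_4|,$$
$$a_1=1+\tfrac12|c_1+c_2-c_3-c_4|,\qquad a_\infty=p-1-\tfrac12\textstyle\sum c_l.$$
Below, $\bullet$ ranges over the labels $0,z,1,\infty$.

Consider the $\mathfrak{sl}_2$-invariants in $\bigotimes_l\mathrm{Sym}^{c_l}\mathbb C^2$, and put $[rs]=x_ry_s-y_rx_s$. A basis is given by the noncrossing monomials $\prod_{r<s}[rs]^{n_{rs}}$ of multidegree $\mathbf c$, that is, those with $n_{13}n_{24}=0$.

Number these monomials $f_0,\dots,f_k$. With $h=k-j$, the monomial $f_j$ has
$$\{n_{12},n_{34}\}=\{j,j+a_1-1\},\quad \{n_{14},n_{23}\}=\{h,h+a_0-1\},\quad n_{13}+n_{24}=a_z-1.$$
Counting degrees gives
$$a_0+a_z+a_1+a_\infty+2(k-1)=p.\tag{3}$$

The split Casimir operator on the first two factors is
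$$\Omega_{12}=\tfrac12c_1c_2-[12](\partial_{x_1}\partial_{y_2}-\partial_{y_1}\partial_{x_2}),$$
and similarly for $\Omega_{23}$. After subtracting a scalar from each, differentiation gives
$$\begin{aligned}\Omega_{12}f_j&=h(a_0+a_z+h-1)f_j+h(a_0+h-1)f_{j+1},\\ \Omega_{23}f_j&=j(a_1+a_z+j-1)f_j+j(a_1+j-1)f_{j-1}.\end{aligned}$$
The Knizhnik–Zamolodchikov equation on $B=\mathbb P^1\setminus\{0,1,\infty\}$ is
$$Y'=\gamma\Big(\frac{\Omega_{12}}z+\frac{\Omega_{23}}{z-1}\Big)Y.\tag{4}$$

**Lemma 3.** Suppose $e^{\pi i\gamma}$ has order $p$ and the monodromy of (4) is irreducible. Then this monodromy is projectively isomorphic to a Galois conjugate of the four-holed sphere representation.

*Proof.* For irrational $\gamma$, the Drinfeld–Kohno theorem [EFK] identifies the monodromy with the quantum pure braid representation at $q=e^{\pi i\gamma}$, after rescaling the two generators.

In that representation the generators have eigenvalues that are integer powers of $q$, and their eigenbases differ by a matrix of $6j$-symbols [MV]. By (2), this matrix is regular and invertible at primitive $p$-th roots of unity, where it gives the TQFT representation.

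Traces are continuous in $\gamma$, so the two characters agree at the given value. Since one representation is irreducible, they are isomorphic. ∎

### 3.2 Choosing the Galois conjugate

Call $(\gamma,\alpha_\bullet)$ *adapted* if $\gamma=2^r/p<\frac12$ for some $r\ge1$, and
$$0<\alpha_\bullet<1,\quad \alpha_\bullet\equiv\gamma a_\bullet \pmod 1,\quad p\alpha_\bullet\in2\mathbb Z,\quad \sum_\bullet\alpha_\bullet+2(k-1)\gamma=2.\tag{5}$$

**Lemma 4.** Adapted parameters exist when $k\ge3$.

*Proof.* Let $\alpha_\bullet^{(r)}\in(0,1)$ be the fractional part of $2^ra_\bullet/p$. It never equals $\frac12$. By (3), the identity
$$\sum_\bullet\alpha^{(r)}_\bullet+2(k-1)2^r/p=1$$
holds for $r=0$.

Suppose it holds for $r$ and some $\alpha^{(r)}_\bullet$ exceeds $\frac12$. Then exactly one does, so the identity holds for $r+1$. It cannot hold for all $r$, because $2^r$ is unbounded. Hence it holds for some $r$ with every $\alpha^{(r)}_\bullet<\frac12$.

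Take $\alpha_\bullet=2\alpha_\bullet^{(r)}$ and $\gamma=2^{r+1}/p$. Then (5) holds, and it gives $\gamma<1/(k-1)\le\frac12$. ∎

### 3.3 An irreducible variation of Hodge structure

Fix adapted parameters, allowing any $k\ge1$. Let $X_z$ be the unordered configuration space of $k$ points in $\mathbb C\setminus\{0,z,1\}$. It carries the multivalued form
$$\omega=\prod_l t_l^{\alpha_0-1}(t_l-z)^{\alpha_z-1}(t_l-1)^{\alpha_1-1}\prod_{l<l'}(t_l-t_{l'})^{2\gamma}\,dt_1\wedge\dots\wedge dt_k.$$
By (5), its exponent at $t_l=\infty$ is $\alpha_\infty-1$.

Put $\xi=e^{2\pi i\gamma}$, which has order $p$. The rank one local system $L$ defined by $\omega$ has monodromy $-\xi$ under a half twist. Its monodromy is $\xi^{a_\bullet}$ when one point circles $\bullet$. Let $\mathcal H$ be the local system on $B$ formed by the degree $k$ twisted cohomology groups containing $[\omega]$.

**Lemma 5.** Twisted cohomology of $X_z$ agrees with its compactly supported version, and $\mathcal H$ has rank $k+1$.

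*Proof.* Embed $X_z$ in $\mathrm{Sym}^k\mathbb P^1$. Near a boundary point, $X_z$ is a product of configuration spaces of discs and punctured discs. At least one factor is a classifying space for an Artin group of type $A_{l-1}$ with $2\le l\le k$, or of type $B_l$ with $1\le l\le k$. We show that $L$ has no cohomology on such a factor.

That cohomology is computed by Salvetti's complex [CMS, §§2.3 and 3.1]. It has a basis indexed by the subsets $I$ of the Coxeter generators. The coefficients of its differential are $\pm W_{I\cup\{s\}}/W_I$, with the simplicial signs, where $W_I$ is the weighted Poincaré polynomial.

Each $W_I$ is a product of factors $1+\xi+\dots+\xi^{j}$ and $1-\xi^{a_\bullet+j}$ with $0\le j<k$. These are nonzero, because (3) gives $k<p$ and $a_\bullet+k-1<p$. After rescaling the basis by the $W_I$, the complex becomes the augmented cochain complex of a simplex. So it is acyclic. The same holds for $L^\vee$.

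Thus the extension of $L$ by zero equals its derived direct image, which proves the first claim. Since $X_z$ is affine, the cohomology is concentrated in degree $k$. Its dimension is $|\chi(X_z)|=|\binom{-2}{k}|=k+1$. ∎

By duality, each real chamber in $X_z$ comes from a unique compact twisted homology class. A convergent integral over the chamber equals the period on that class. For generic exponents this is the usual regularization [AK]. It persists here because both sides are holomorphic in the exponents on the open set where the factors above are nonzero and the integral converges.

**Lemma 6.** The local system $\mathcal H$ underlies a VHS whose top piece $F^k$ is generically spanned by $\omega$. It is irreducible.

*Proof.* The space $\mathcal H_z$ is an eigenspace in the cohomology of a finite cyclic cover of $X_z$. By Lemma 5 it comes from a smooth compactification of that cover, so it is pure of weight $k$. This gives a VHS on a Zariski open subset of $B$, and on all of $B$ by (H2).

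The piece $F^k$ consists of the square-integrable holomorphic forms in the eigenspace. These have the form $f\omega$, with $f$ a symmetric rational function regular on $X_z$. The form $\omega$ itself is square-integrable, since $\alpha_\bullet>0$ and $\gamma>0$.

If $f\omega$ is square-integrable, then $f$ has no pole along $t_l=\bullet$, because $\alpha_\bullet<1$. A pole along a diagonal would have even order by symmetry, and is excluded by $\gamma<\frac12$. So $f$ is constant, and $F^k$ has rank one.

By (H1), $\omega$ therefore lies in an irreducible summand of $\mathcal H$. To show that this summand is all of $\mathcal H$, it suffices to find $k+1$ periods of $\omega$ that are linearly independent functions of $z$.

For $0<z<1$ and $0\le j\le k$, integrate over the chamber with $j$ points in $(0,z)$ and $k-j$ points in $(1,\infty)$. Substitute $t_l=z\tau_l$ in the first $j$ variables. The period is then $z^{e_j}$ times a function that is holomorphic and nonzero at 0, where
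$$e_j=j(\alpha_0+\alpha_z-1)+j(j-1)\gamma.\tag{6}$$
For $j\ne j'$ we have
$$e_j-e_{j'}=(j-j')\big(\alpha_0+\alpha_z-1+(j+j'-1)\gamma\big).$$
By (5), $p$ times the last factor is an odd integer. So the exponents are distinct, and the periods are independent. ∎

**Lemma 7.** The solution local system of (4) is isomorphic to $\mathcal H^\vee$.

*Proof.* Put
$$M=\prod_l t_l^{\gamma a_0}(t_l-z)^{\gamma a_z}(t_l-1)^{\gamma a_1}\prod_{l<l'}(t_l-t_{l'})^{2\gamma},$$
$$u(t)=\frac1t-\frac1{t-z},\qquad v(t)=\frac1{t-1}-\frac1{t-z}.$$
The form $M\,dt$ has the same monodromy as $\omega$.

Take a flat family of compact twisted cycles and lift it to the ordered configuration space. With $h=k-j$, let $Y_j$ be the integral of
$$M\,u(t_1)\cdots u(t_h)\,v(t_{h+1})\cdots v(t_k)\,dt.$$
Such an integral is unchanged if the rational factor is symmetrized.

Differentiate using the vector field
$$\mathcal D=\partial_z+\sum_{l\le h}\frac{t_l}{z}\partial_{t_l}+\sum_{l>h}\frac{t_l-1}{z-1}\partial_{t_l}.$$
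It preserves $u(t_l)dt_l$ for $l\le h$ and $v(t_l)dt_l$ for $l>h$. So differentiation inserts the factor $\mathcal D\log M$.

Let $t$ range over the first $h$ variables and $t'$ over the others. Then
$$\frac{\mathcal D\log M}{\gamma}=\frac{h(a_0+a_z+h-1)}z+\frac{j(a_1+a_z+j-1)}{z-1}+\sum_t\frac{a_1t}{z(t-1)}+\sum_{t'}\frac{a_0(t'-1)}{(z-1)t'}+2\sum_{t,t'}K(t,t'),$$
where $K(t,t')=\big(\frac tz-\frac{t'-1}{z-1}\big)/(t-t')$. Direct calculation gives
$$\frac{t\,u(t)}{z(t-1)}=\frac{v(t)}{z-1},\qquad \frac{(t-1)v(t)}{(z-1)t}=\frac{u(t)}z,$$
$$K(t,t')u(t)v(t')+K(t',t)u(t')v(t)=\frac{u(t)u(t')}z+\frac{v(t)v(t')}{z-1}.$$
Consequently
$$\frac{Y_j'}\gamma=\frac{h(a_0+a_z+h-1)Y_j+j(a_0+h)Y_{j-1}}z+\frac{j(a_1+a_z+j-1)Y_j+h(a_1+j)Y_{j+1}}{z-1}.$$
This says that $\sum_j\binom kjY_jf_j$ solves (4).

We have defined a morphism from $\mathcal H^\vee$ to the solution local system. It is nonzero, because the integral $Y_0$ over the chamber in $(0,z)^k$ converges and its integrand has constant phase. The source is irreducible and both ranks are $k+1$, so the morphism is an isomorphism. ∎

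Lemmas 3, 4, 6 and 7 prove Proposition 1 for $k\ge3$. ∎

### 3.4 Proof of Proposition 2

Tensoring with $J$ if necessary, take all four colors equal to $k=(p-3)/2$. Then $(a_0,a_z,a_1,a_\infty)=(1,1,1,2)$. The parameters
$$\gamma=\alpha_0=\alpha_z=\alpha_1=2/p,\qquad\alpha_\infty=4/p$$
are adapted. Let $\mathfrak m$ be the Lie algebra of the algebraic monodromy group of $\mathcal H$. By Lemmas 3, 6 and 7, it suffices to show that $\mathfrak m\supseteq\mathfrak{sl}_{k+1}$.

**Local exponents.** By (6), the periods of $\omega$ have exponents $j(2j+2-p)/p$ at $z=0$. By symmetry they have the same exponents at $z=1$.

At infinity, use the chambers with $j$ points in $(z,\infty)$ and $k-j$ points in $(0,1)$. The exponents in $1/z$ are $k(1-2/p)+j(2j+4-p)/p$.

Completing the square, with $p=2k+3$, puts these lists in increasing order:
$$\frac{l(l+1)-k(k+1)}{2p}\ \text{ at }0\text{ and }1,\qquad \frac{l(l+1)+3k(k+1)}{2p}\ \text{ at }\infty\qquad(0\le l\le k).\tag{7}$$
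In particular, all three local monodromies are diagonalizable, of order dividing $p$.

Pull back to the projective Fermat curve $x^p+y^p=1$ by $z=x^p$. This map has degree $p^2$ and ramification index $p$ over $0,1,\infty$. By (H2), the VHS extends to the compact curve. Let $E$ be its flat bundle. The pullback does not change $\mathfrak m$.

**Degrees of the osculating bundles.** Put $D=\nabla_{d/dz}$. Let $O_j\subseteq E$ be the subbundle generically spanned by $\omega,D\omega,\dots,D^j\omega$. It has rank $j+1$, since the periods are independent.

The section $s_j=\omega\wedge\dots\wedge D^j\omega$ of $\det O_j$ is meromorphic, and it is holomorphic over $B$. Its coordinates in a flat frame are Wronskians of periods.

Measured in the base coordinate, the order of $s_j$ at 0 or 1 is the sum of the $j+1$ smallest exponents, minus $\binom{j+1}2$. At infinity it is the corresponding sum plus $\binom{j+1}2$. By (7), the total order of $s_j$ over these three points is
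$$d_j=p^2\Big[\frac{(j+1)k(k+1)}{2p}+\frac{j(j+1)(j+2)}{2p}-\frac{j(j+1)}2\Big]=\frac p2(j+1)(k-j)(k+1-j).$$
Since $d_k=0=\deg E$, the section $s_k$ has no zeros over $B$. Hence no $s_j$ does, and $\deg O_j=d_j$.

**The Higgs field has one Jordan block.** Let $j$ be maximal with $\theta^j\omega\not\equiv0$. Give $O_j$ the filtration induced by the Hodge filtration. Its associated graded sheaf has degree $d_j$ and is generically spanned by $\omega,\theta\omega,\dots,\theta^j\omega$. The saturation of this sheaf is $\theta$-stable, so (H3) gives $d_j\le0$. This forces $j=k$.

Thus $F^{k-l}=O_l$ for all $l$, and at a general point $\theta$ has a single Jordan block.

**Conclusion.** The algebraic monodromy group is reductive by (H1), so $\mathfrak m$ is the annihilator of the invariant tensors. By (H1) again, these tensors are sums of flat tensors of pure Hodge type, and $\theta$ kills such tensors. Hence $\theta\in\mathfrak m$. Being nilpotent, it lies in $[\mathfrak m,\mathfrak m]$.

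Suppose that $[\mathfrak m,\mathfrak m]\ne\mathfrak{sl}_{k+1}$. Then $k\ge2$. By (K), this algebra acts irreducibly and preserves a nondegenerate bilinear form, which is unique up to a scalar.

So $\mathcal H\cong\mathcal H^\vee\otimes\chi$ on the Fermat curve, for a rank one local system $\chi$. Taking determinants shows that $\chi$ is unitary. By (H1) the isomorphism matches the Hodge flags, so
$$O_0\cong(E/O_{k-1})^\vee\otimes\chi.$$
Therefore $d_0=d_{k-1}$, that is, $k(k+1)=2k$. This contradicts $k\ge2$. ∎

## 4. Proof of Theorem A

Take $A$ unitary, and let $Z$ be the orthogonal projection onto an invariant subspace of $V$. We show that $Z$ is scalar.

Let $\Pi$ be the projection onto a block of a multicurve. The compression $\Pi Z\Pi$ commutes with the mapping class group of the cut surface. So **if the block is irreducible, the compression is scalar on it**. Two irreducible blocks with nonzero intersection have the same scalar. None of this requires different blocks to be nonisomorphic.

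For a pants decomposition $\mathcal P$, let $Z_{\mathcal P}$ be the diagonal part of $Z$ in the associated basis. It suffices to show that every $Z_{\mathcal P}$ is scalar. That scalar must be $\lambda=\operatorname{tr}Z/\dim V$. Every multicurve operator $C$ is diagonal in some pants basis, so then $\operatorname{tr}((Z-\lambda)C)=0$. By (T3), $Z=\lambda$.

**Step 1: genus zero.** Suppose $\mathcal P$ and $\mathcal P'$ differ in one curve. The nonzero blocks of $\mathcal P\cap\mathcal P'$ are irreducible by Proposition 1, so $Z_{\mathcal P}=Z_{\mathcal P'}$.

Such moves connect all pants decompositions [Ha]. The common value of the $Z_{\mathcal P}$ therefore commutes with every multicurve operator. It is scalar by (T3).

Now let $g\ge1$. Every pants decomposition contains curves $\delta_1,\dots,\delta_g$ with connected planar complement. Fix such curves. By Step 1, $Z$ compresses to a scalar $F(x)$ on each nonzero block, where $x\in\Lambda^g$. It remains to prove that $F$ is constant.

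**Step 2: a two-holed torus with colors $0<a\le b$.** Complete $\delta_1$ to a pants decomposition by a second nonseparating curve. The basis is indexed by the even pairs $(x,x')$ with
$$|x-x'|\le a,\qquad b\le x+x'\le2p-4-b.$$
By Step 1, the diagonal entry of $Z$ depends only on $x$, and also only on $x'$.

In the coordinates $(\frac{x-x'}2,\frac{x+x'}2)$, these pairs are the squares of one color on a rectangular chessboard with at least two rows and two columns. Diagonal steps connect those squares, and each step fixes $x$ or $x'$. So $F$ is constant, and Theorem A holds for these surfaces.

**Step 3: changing one color to $\mu$.** Consider a nonzero block $x$. Suppose that the cut surface has at least two holes of nonzero color besides the two sides of $\delta_l$. We claim that replacing $x_l$ by $\mu$ gives a nonzero block with the same value of $F$.

Let $y_1,\dots,y_r$ be the colors of the other holes, with $y_1,y_2\ne0$. Choose a curve $\epsilon$ enclosing the holes $y_2,\dots,y_r$. Since the block is nonzero, there is a color $b\in y_2\otimes\dots\otimes y_r$ for which the sphere colored $(x_l,x_l,y_1,b)$ has nonzero space.

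We may take $b\ne0$. Indeed, if $b=0$ works, then $y_1\in x_l\otimes x_l$ and $y_2\in y_3\otimes\dots\otimes y_r$. Since $2\in y\otimes y$ for every nonzero color $y$, the color $b=2$ works too.

Now reglue $\delta_l$, and cut along $\epsilon$ with color $b$. The resulting block is the tensor product of a planar space and the two-holed torus space colored $(y_1,b)$. It is irreducible by Steps 1 and 2. It meets the block $x$. By (T4), it also meets the block with $x_l$ replaced by $\mu$. This proves the claim.

If at least two boundary colors of $\Sigma$ are nonzero, the claim gives $F(x)=F(\mu,\dots,\mu)$ for every $x$. The same equality holds if $g\ge2$ and some $x_l\ne0$: change the other coordinates first, and then $x_l$.

If exactly one boundary color is nonzero, the block $x=0$ vanishes. So the only remaining case is $g\ge2$, $\mathbf c=0$, $x=0$.

**Step 4: the zero coloring.** Compress $Z-F(\mu,\dots,\mu)$ to the block where $\delta_2,\dots,\delta_g$ have color 0. This gives an operator $Z'$ on the closed torus space that commutes with its mapping class group.

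That space has a basis $w_0,\dots,w_{m-1}$, where $w_j$ is the core of the solid torus colored $j$, or equivalently $p-2-j$ [BHMV]. The curve operator of a longitude $\epsilon$ acts by
$$C_\epsilon w_j=w_{j-1}+w_{j+1},\qquad w_{-1}=0,\quad w_m=w_{m-1}.$$
By Step 3, $Z'_{jj}=0$ for $j>0$.

For $j\le m-2$, the twist eigenvalues on $w_{j+1}$ and $w_j$ have ratio $(-A)^{2j+3}\ne1$. Hence $Z'_{j,j+1}=Z'_{j+1,j}=0$. It follows that $\operatorname{tr}(Z'C_\epsilon)=0$.

The operators $C_\epsilon$ and $C_{\delta_1}$ are conjugate by a mapping class. Therefore
$$0=\operatorname{tr}(Z'C_{\delta_1})=-(q+q^{-1})Z'_{00}.$$
So $Z'_{00}=0$, and $F$ is constant. ∎

## 5. Proof of Theorem B

Take $A$ unitary. Let $\mathfrak g$ be the complexified Lie algebra of the closure of the group of all unitary lifts of mapping classes.

Call a subspace $W\subseteq V$ *full* if $\dim W\ge2$ and $\mathfrak g\supseteq\mathfrak{sl}(W)$, where $\mathfrak{sl}(W)$ acts by zero on $W^\perp$. Mapping classes permute the full subspaces. We must show that $V$ is full.

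The next lemma is a form of the bridge lemma of [AA].

**Lemma 8.** If $W$ and $W'$ are full and $W\cap W'\ne0$, then $W+W'$ is full.

*Proof.* Take a unit vector $e\in W\cap W'$. By linearity, $\mathfrak g$ contains $w\otimes e^*$ and $e\otimes w^*$ for all $w\in(W+W')\cap e^\perp$. These operators generate $\mathfrak{sl}(W+W')$. ∎

Consequently, if $U$ is a maximal full subspace and a mapping class $f$ satisfies $fU\cap U\ne0$, then $fU=U$.

We induct on $3g-3+n$ among surfaces of weight at least 4. The base case is Proposition 2, where the dimension is $m\ge2$. Beyond the base case, call a curve $\delta$ *good* in either of these situations:

- $g\ge1$ and $\delta$ is nonseparating;
- $g=0$, and $\delta$ cuts off a pair of pants containing a hole colored $\mu$, with at least three holes colored $\mu$ on the other side.

**Lemma 9.** If $\delta$ is good, the block $W_\delta$ where $\delta$ has color $\mu$ is full.

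*Proof.* Let $\Sigma'$ be the cut surface, discarding the pair of pants in the second situation. Write $V=\bigoplus_xV_x$ according to the color of $\delta$. Each nonzero $V_x$ is a TQFT space of $\Sigma'$. The block $V_\mu$ is nonzero and has weight at least 4, so the induction hypothesis applies to it.

Next we compare dimensions. In the first situation, fuse the two new holes, colored $(x,x)$. In the second, fuse the new hole with a hole colored $\mu$. What remains has weight at least 2, so by (T4) every fusion outcome contributes a positive dimension, independent of $x$. By (1), all outcomes occur when $x=\mu$, and only then. Hence
$$\dim V_x<\dim V_\mu\qquad(x\ne\mu).$$

The subalgebra of $\mathfrak g$ coming from $\mathrm{Mod}(\Sigma')$ is reductive. By induction it has a simple ideal mapping isomorphically onto $\mathfrak{sl}(V_\mu)$. This ideal has no nontrivial module of dimension less than $\dim V_\mu$. So it kills every other block. ∎

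It now suffices to find a full subspace that is invariant under $\mathrm{Mod}(\Sigma)$. By Theorem A, such a subspace is all of $V$.

**Case $g\ge1$.** Fix a nonseparating curve $\delta$ and a maximal full subspace $U\supseteq W_\delta$. The group $\mathrm{Mod}(\Sigma)$ is generated by twists about curves $\epsilon$ that meet $\delta$ at most once [Ge]. If $\epsilon$ is disjoint from $\delta$, then $T_\epsilon$ preserves $W_\delta$, and hence $U$.

Otherwise $\delta\cup\epsilon$ has a one-holed torus neighborhood. Consider the block where the boundary of this torus has color $p-3$. The torus factor is a line, on which $\delta$ has color $\mu$, because $p-3\in x\otimes x$ only for $x=\mu$. The other factor is nonzero by (T4).

This block is therefore a nonzero subspace of $W_\delta$ preserved by $T_\epsilon$. Again $T_\epsilon U=U$.

**Case $g=0$, $n\ge5$.** Draw $\Sigma$ as a disc whose inner holes lie at the vertices of a regular polygon. Choose the outer boundary so that four inner holes, labeled $1,\dots,4$, have color $\mu$.

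For $l\le4$, let $\delta_l$ bound a neighborhood of the union of the outer boundary, hole $l$, and the radial arc between them. These four curves are good.

Two of them, $\delta_l$ and $\delta_{l'}$, lie in a four-holed sphere bounded by the outer boundary, holes $l$ and $l'$, and a fourth curve. Color that fourth curve 0. The resulting block is nonzero by (T4), and both $\delta_l$ and $\delta_{l'}$ have color $\mu$ on it. By Lemma 8, one maximal full subspace $U$ contains all four $W_{\delta_l}$.

The group $\mathrm{Mod}(\Sigma)$ is generated by boundary twists and by twists around pairs of inner holes joined by a chord. Each of these curves is disjoint from some $\delta_l$. So each generator preserves some $W_{\delta_l}$, and hence preserves $U$. ∎

## 6. Proofs of Theorem C and Corollary D

**Proof of Theorem C.** It suffices to treat finitely many factors. They are nonabelian simple compact groups, and by Theorem B the closed image surjects onto each of them.

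By Goursat's lemma, the closed image is the whole product unless two of the projections differ by an isomorphism. Such an isomorphism is induced by a unitary or antiunitary map of the two spaces. So it suffices to recover $(p,\mathbf c)$ from the projective representation, up to duality.

Every color occurs on a nonseparating curve, by (T4). By (T2), the twist about it has projective order exactly $p$, since the colors 2 and 0 give the ratio $A^8$. This recovers $p$.

To recover $c_l$, cut $\Sigma$ along $g$ curves to obtain a sphere with $2g\ge4$ new holes. Let $S$ be a four-holed sphere bounded by hole $l$, two of the new holes, and a curve enclosing all the remaining holes.

By Proposition 1, the irreducible constituents of $V$ under $\mathrm{Mod}(S)$ are spaces $V_p(S,(c_l,x,y,y'))$. By (1), each has dimension at most $\nu(c_l)$. Equality holds for $x=y=y'=\mu$, and this constituent occurs by (T4). So the largest dimension of a constituent is $\nu(c_l)$, which determines $c_l$. ∎

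**Proof of Corollary D.** For even $\ell\ge4$, the representation is reducible by [AF].

In the SU(2) theory, $A$ has order $4\ell+8$, and (T2) and (T3) still hold. The possible twist eigenvalues are $1,-A^3$ for $\ell=1$, and $1,-A^3,-1$ for $\ell=2$. They are distinct in both cases. So curve operators are polynomials in twists, and (T3) gives irreducibility.

For odd $\ell\ge3$, put $p=\ell+2$. By [BHMV, Theorem 1.5], $V_{2p}\cong V_2'\otimes V_p$. The same formula with $p=3$ identifies $V_2'$, projectively and up to Galois conjugacy, with the representation for $\ell=1$. So $V_2'$ is irreducible, and Dehn twists have projective order dividing 4 on it.

On $V_p$, Dehn twists have projective order dividing $p$. Since $\gcd(4,p)=1$ and twists generate the group, the projective image on $V_2'\otimes V_p$ is the direct product of the two images. Theorem A now gives irreducibility. ∎
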